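\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\EL}{\mathcal{EL}_n}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}

\title{Ending laminations for the sphere complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the Gromov boundary of the sphere complex (or free splitting complex) of a free group with a space of laminations. We prove that this boundary is finite-dimensional, and that the complex has finite asymptotic dimension. The proofs rest on a distance formula in terms of words.
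\end{abstract}

\section*{Introduction}

The \emph{sphere complex} $FS_n$, whose simplices are the sphere systems in $\#_nS^1\times S^2$, was introduced by Hatcher (\cite{Hat}). It is the simplicial completion of the outer space of Culler and Vogtmann (\cite{CV}), and is also known as the free splitting complex of $F_n$. Handel and Mosher proved that it is hyperbolic, and that fold paths are unparametrized quasi-geodesics (\cite{HM1}). Surgery paths, whose progress in the thick part of outer space had been estimated by Horbez through intersection numbers (\cite{Hor1}), are unparametrized quasi-geodesics as well (\cite{HH}). One would like to know which of these paths go to infinity, and where they end. For the curve complex of a surface, the answer is Klarreich's theorem that the boundary is the space of ending laminations (\cite{Kla}). That space is finite-dimensional (\cite{Gab}), and the curve complex has finite asymptotic dimension (\cite{BF}).

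The boundary of the free factor complex was described in terms of $\mathbb{R}$-trees by Bestvina--Reynolds (\cite{BR}) and Hamenst\"adt (\cite{Ham2}), and that of the cyclic splitting graph by Horbez (\cite{Hor2}). Both are finite-dimensional, by a theorem of Bestvina, Horbez and Wade which does not cover $FS_n$ (\cite{BHW}). For the sphere complex, a description by equivalence classes of trees is proposed in the preprint \cite{Ham2}. Another was announced by Bestvina, Feighn and Reynolds, and to our knowledge has not appeared. The closest published result is due to Handel and Mosher, who showed that the fixed points of loxodromic outer automorphisms correspond to filling attracting laminations (\cite{HM2}). This accounts for countably many boundary points.

We describe the whole boundary by laminations. A line in the Cayley tree of $F_n$ is \emph{recurrent} if each of its finite subwords occurs infinitely often in it, up to inversion. It is \emph{filling} if its two ends do not lie in the boundary of a common proper free factor, and \emph{locally primitive} if it is a limit of axes of primitive elements. An \emph{ending lamination} is the closure of the $F_n$-orbit of a line with these three properties. We write $L(\Lambda)$ for the set of finite subwords of the leaves of $\Lambda$, and we give the set $\EL$ of ending laminations the topology generated by the sets $\{\Lambda\mid u\in L(\Lambda)\}$. This is the analog of the coarse Hausdorff topology of \cite{Ham1}.

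\medskip
\noindent\textbf{Main theorem} : \textit{Let $n\ge 2$.}
\begin{enumerate}
\item \textit{There is an $Out(F_n)$-equivariant homeomorphism from $\EL$ to the Gromov boundary $\partial FS_n$.}
\item \textit{The complex $FS_n$ has finite asymptotic dimension, and $\partial FS_n$ has finite covering dimension.}
\end{enumerate}

To our knowledge, both finiteness statements are new. The bounds we get are very large.

In section \ref{sec1}, we review free splittings and fold paths, and define the \emph{height} of a word. This is the maximal length of a chain of subwords in which the returns of each word inside the next one fill $F_n$.

In section \ref{sec2}, we attach to every free splitting $S$ a set of words $L(S)$. These are the words read in the slices of Guirardel's core (\cite{Gui}) between $S$ and the Cayley tree. Intersection numbers count the edges in these slices, and they estimate the Lipschitz metric (\cite{Hor1}). We show that heights estimate the metric of $FS_n$. Let $h(S)$ and $h(S,S')$ be the maximal heights of a word in $L(S)$ and in $L(S)\cap L(S')$.

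\medskip
\noindent\textbf{Theorem} : \textit{For all $n\ge 2$, there exists $K$ such that for all free splittings $S,S'$, the number $\Delta=h(S)+h(S')-2h(S,S')$ satisfies}
\[\tfrac12\Delta\le d(S,S')\le K\Delta+K.\]

The growth of heights along fold paths (section \ref{sec2.3}) is close to the ``strong two over all'' theorem of Handel and Mosher, who also use the subgroups generated by the self-overlaps of a path (see \cite{HM3} for an overview). We give a direct proof of the version we need. The other key result of section \ref{sec2} is a nesting property: a word lying deep inside one word of $L(S)$ occurs in all sufficiently high words of $L(S)$.

Section \ref{sec3} contains the description of the boundary, together with criteria for the convergence of a sequence of splittings and of an infinite fold path. Section \ref{sec4} deals with dimension. Its main step is the following statement, which plays the role that tight geodesics play in \cite{BF}.

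\medskip
\noindent\textbf{Proposition} : \textit{For all $n\ge2$, there exist $N,Q$ such that for every integer $t_0\ge 1$, one can choose for each $S$ with $h(S)\ge t_0+Q$ a word $\Phi(S)\in L(S)$ of height at least $t_0$, in such a way that $\Phi$ takes at most $N$ values on each set $\{S\mid h(S,S_0)\ge t_0+Q\}$.}

\section{Preliminaries}\label{sec1}

Throughout, $F=F_n$, and all constants depend only on $n$. The trivial subgroup counts as a proper free factor.

\subsection{The sphere complex in terms of trees}

A \emph{free splitting} is a nontrivial minimal action of $F$ on a simplicial tree with trivial edge stabilizers, up to equivariant homeomorphism. Its vertex stabilizers are proper free factors. Its \emph{natural vertices} are the points of valence at least three, and they divide it into \emph{natural edges}. There are at most $3n-3$ orbits of natural edges, and at most $2n-2$ orbits of natural vertices.

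We regard $FS_n$ as the graph whose vertices are the free splittings, two of them being joined when one is a collapse of the other. This is the $1$-skeleton of the barycentric subdivision of Hatcher's complex. We denote its metric by $d$.

By a \emph{rose}, we mean the Cayley tree of a basis. Every free splitting $S$ is a collapse of a free action, so it lies at distance at most $2$ from a rose, which we choose once and denote by $R(S)$. We fix a rose $X$ as a basepoint, and write $(S|S')$ for the Gromov product at $X$. The minimal subtree in $X$ of a nontrivial free factor $A$ is denoted by $X_A$.

\subsection{Fold paths}

An equivariant piecewise linear map between free splittings is \emph{foldable} if it is injective on natural edges, and if the directions at each natural vertex have at least three distinct images. Directions with the same image form a \emph{gate}. A foldable map is onto and sends natural vertices to natural vertices. Hence every natural edge of the target lies in the image of a natural edge of the source.

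\begin{theo}[{Handel--Mosher \cite[sections 2 and 5]{HM1}}]\label{hm}
The graph $FS_n$ is hyperbolic. Every foldable map $S\to T$ factors as a \emph{fold path} $S=S_0\to S_1\to\dots\to S_k=T$, in which all compositions are foldable and $d(S_i,S_{i+1})\le 2$. Fold paths are uniform unparametrized quasi-geodesics. In particular, they lie at bounded Hausdorff distance from the geodesics with the same endpoints. \qed
\end{theo}

Let $f$ be an equivariant map from a free splitting $G$ to a rose, which sends edges to edges after $G$ is subdivided into \emph{unit edges}. Foldable maps to a rose are of this kind. The \emph{volume} $\vol(G)$ is the number of orbits of unit edges. A path in $G$ is \emph{legal} if $f$ is injective on it. If $f$ is foldable, then every edge lies on a legal line.

We use bounded cancellation in the following form (\cite{Coo}, \cite[Lemma 3.1]{BFH1}). It holds because the map is a composition of at most $V$ folds of unit edges followed by an embedding, and each fold contributes at most $1$.

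\begin{lemma}\label{bbt}
Let a group act freely on simplicial trees $T$ and $T'$, with $V<\infty$ orbits of edges in $T$. Let $f:T\to T'$ be equivariant and send edges to edges. Then $f([x,y])$ lies in the $V$-neighborhood of $[f(x),f(y)]$ for all $x,y\in T$. \qed
\end{lemma}

\begin{lemma}\label{rose}
Let $R,Y$ be roses. There is a foldable map $f:R\to Y$ such that for every natural edge $E$ of $R$, the segment $f(E)$ lies in a fundamental domain of the axis of a primitive element, whose translation length in $R$ is at most two natural edges.
\end{lemma}

\noindent\textit{Proof} : Let $b_1,\dots,b_n$ be the basis of $R$. The convex proper function $y\mapsto\sum_i d_Y(y,b_iy)$ attains its minimum on a finite subtree of $Y$. Let $y$ be an extremal vertex of this subtree, and let $f$ send the vertex $g$ to $gy$. Moving $y$ across the edge that corresponds to a gate with $k$ directions changes the sum by $2n-2k$. So every gate has at most $n$ directions. If there were only two gates, then two neighbors of $y$ would be minimizers, contrary to extremality. Hence $f$ is foldable.

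If the two ends of the petal $b_i$ lie in different gates, then the axis of $b_i$ is legal. Otherwise their gate contains at most $n-2$ other directions, so it contains no end of some petal $b_j$, and the axis of $b_ib_j$ is legal. \qed

\medskip
The \emph{fold path of $S$} will be a fixed fold path factoring the map $R(S)\to X$ given by this lemma.

\subsection{Words and their heights}

A \emph{word} is a reduced word in the basis of $X$, up to inversion. Equivalently, it is an orbit of nondegenerate segments of $X$ whose endpoints are vertices. These segments are its \emph{copies}, and they have trivial stabilizers. We denote by $|u|$ the length of $u$. A legal path for a map to $X$ \emph{reads} the word given by its image.

\begin{de}
We write $u\prec v$ if there are copies $I\subset J$ of $u$ and $v$ such that
\begin{enumerate}
\item the set of \emph{returns} $\{g\in F\mid gI\subset J\}$ is not contained in a proper free factor, and
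\item the segment $J$ contains four copies of $u$ with disjoint interiors.
\end{enumerate}
We write $u\prec_k v$ if there is a chain $u=u_0\prec\dots\prec u_k=v$. The \emph{height} $h(v)$ is the largest $k$ such that $u\prec_k v$ for some $u$.
\end{de}

The subgroup generated by the returns does not depend on the copy $I\subset J$. The relation $u\prec v$ persists if we shorten $u$ to a subword or extend $v$. So it is transitive, and the height of a subword of $v$ is at most $h(v)$. In a chain $u_0\prec\dots\prec u_k$ with $k=h(u_k)$, we have $h(u_i)=i$. We also speak of the height of a segment, which is $0$ for a point.

We will often use the following consequence of the second condition:
\begin{equation}\label{concat}
\text{if $v$ is a concatenation of at most four words $v_i$, then } h(v)\le 1+\max_i h(v_i).
\end{equation}
Indeed, if $u\prec v$, then one of the four copies of $u$ lies in some $v_i$.

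\section{Heights and the metric on the sphere complex}\label{sec2}

\subsection{The words of a free splitting}

An edge of a free splitting $S$ determines a partition of $\partial F$ into two clopen sets. It can be read in any free action that collapses onto $S$. A segment $I=[p,q]\subset X$ determines two disjoint clopen sets: the set $I^-$ of ends of the rays from $q$ through $p$, and the set $I^+$ of ends of the rays from $p$ through $q$.

\begin{de}
A word $u$ \emph{cuts} $S$ if, for a copy $I$ of $u$, some edge of $S$ separates $I^-$ from $I^+$. We denote by $L(S)$ the set of words that do not cut $S$. We let $h(S)$ and $h(S,S')$ be the suprema of the heights of the words in $L(S)$ and in $L(S)\cap L(S')$, with $\sup\emptyset=0$.
\end{de}

The set $L(S)$ is closed under taking subwords, it can only grow under collapses, and $L(X)=\emptyset$. If both ends of a line of $X$ lie in the boundary of a vertex stabilizer of $S$, then no edge of $S$ separates them, so all the subwords of this line belong to $L(S)$.

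\begin{lemma}\label{lip}
If $u\prec_k v$, $v\in L(S)$ and $d(S,S')\le k$, then $u\in L(S')$. Consequently $h(S)\le d(X,S)$ and $h(S,S')\ge h(S)-d(S,S')$, and $h$ is $1$-Lipschitz.
\end{lemma}

\noindent\textit{Proof} : It is enough to treat the case where $k=1$ and $S$ is a collapse of $S'$. Let $I\subset J$ be copies of $u$ and $v$, and suppose that an edge $e$ of $S'$ separates $I^-$ from $I^+$. For every return $g$, both $e$ and $ge$ separate $J^-$ from $J^+$, and so do all the edges between them. As $v$ does not cut $S$, all these edges are collapsed. Hence all returns fix the vertex of $S$ onto which $e$ collapses, which contradicts $u\prec v$. \qed

\subsection{Comparison with the words read by edges}

Given a foldable map $G\to X$, an \emph{edge word} of $G$ is a word read by a subpath of a natural edge. We denote by $\eta(G)$ the maximal height of an edge word. Along a fold path to $X$, the edge words of a tree are edge words of all earlier trees, and they are read by legal paths in all later trees.

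\begin{lemma}\label{core}
Let $f:G\to X$ be an equivariant map from a subdivided free splitting that sends edges to edges. Let $u\prec_{9n}v$, and let $P$ be a legal path that reads $v$. Then either $P$ contains a translate of every natural edge, or $u$ is read by a subpath of a natural edge.
\end{lemma}

\noindent\textit{Proof} : Assume that neither holds. Let $u=u_0\prec\dots\prec u_{9n}=v$, and let $P_0\subset\dots\subset P_{9n}=P$ read these words. Let $\Gamma_i$ be the union of the translates of the natural edges contained in $P_i$. These are nested proper subforests, so $\Gamma_i=\Gamma_{i+3}$ for some $i$. Note that $\Gamma_i$ has at most $|u_i|$ orbits of unit edges.

The path $P_{i+3}$ consists of a path in a component $C$ of $\Gamma_i$, preceded and followed by parts of natural edges. These two parts contain no copy of $u$. So the second of four disjoint copies of $u_{i+2}$ in $P_{i+3}$ lies in $C$. Let $J\subset X$ be its image, and let $I\subset J$ be a copy of $u_{i+1}$.

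The stabilizer $A$ of $C$ is a proper free factor, so some return $g$ of $I$ in $J$ is not in $A$. Then $C$ and $C'=g^{-1}C$ are distinct components, and both contain a legal lift of $I$. Their stabilizers $A$ and $A'$ fix distinct vertices of a free splitting, so they generate $A*A'$.

Glue the graphs $C/A$ and $C'/A'$ at the images of the initial points of the two lifts. The universal cover of this wedge maps to $X$, equivariantly under $A*A'$. The two lifts form a geodesic in it, whose endpoints have the same image. Lemma \ref{bbt} gives $|u_{i+1}|\le 2|u_i|$, whereas $|u_{i+1}|\ge 4|u_i|$. \qed

\medskip
From now on, we let $a=9n+2$.

\begin{prop}\label{edge}
Let $f:S\to X$ be foldable.
\begin{enumerate}
\item If $u\prec v$ and $v$ is an edge word of $S$, then $u\in L(S)$.
\item If $u\prec_a v$ and $v\in L(S)$, then $u$ is an edge word of $S$.
\end{enumerate}
In particular, we have $\eta(S)-1\le h(S)\le\eta(S)+a$.
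\end{prop}

\noindent\textit{Proof} : 1. Let $E$ be a natural edge whose image contains two distinct copies $I$ and $gI$ of $u$. From each endpoint of $E$, there are two legal rays which start in distinct gates, different from that of $E$. So one endpoint of $E$ lies on a line with both ends in $I^-$, and the other lies on a line with both ends in $I^+$. Hence a natural edge $e$ that separates $I^-$ from $I^+$ must be $E$. The same argument for $gI$ then gives $ge=E$, so $g=1$, a contradiction.

\medskip
2. Write $u\prec_{9n}v''\prec v'\prec v$, and let $J$ be a copy of $v$. We will construct a quotient of $S$ of volume at least $|v'|$, in which $v'$ is read by a legal path.

As $v$ does not cut $S$, the convex hulls of $J^-$ and $J^+$ in $S$ share a vertex $s$. The projection of $f(s)$ to $J$ has two disjoint copies of $v'$ on the same side. So for one of the endpoints $p$ of $J$, say the one next to $J^+$, there is a vertex $q\in[f(s),p]$ such that $[f(s),q]$ contains a copy of $v'$ and $d_X(q,p)\ge |v'|$. Choose two rays from $s$, with distinct initial directions and with ends in $J^+$. Their images cover $[f(s),p]$. For $z\in[f(s),p]$, let $y_z$ and $y_z'$ be their first points that map to $z$.

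For vertices $x,y$ of the subdivided tree $S$ with $f(x)=f(y)$, let $D(x,y)$ be the largest distance from $f(x)$ to a point of $f([x,y])$. Let $\tau=D(y_q,y'_q)$. The image of $[y_q,y'_q]$ lies on the side of $q$ that contains $f(s)$, so
\[D(y_p,y'_p)\ge\tau+d_X(q,p).\]

Following Skora (\cite{Sko}, see also \cite{GL}), we identify $x$ and $y$ whenever $f(x)=f(y)$ and $D(x,y)\le\tau$. This is an invariant equivalence relation. We also identify edges with the same endpoints, and get a factorization $S\xrightarrow{\pi}G\to X$.

The graph $G$ is a tree. Indeed, it suffices to show that $\pi([x,y])$ is null-homotopic when $x$ and $y$ are identified, and this follows by induction on the length of $[x,y]$. Either an interior vertex maps to $f(x)$, and it is then identified with $x$, or the first and last edges of $[x,y]$ are identified. Since legal lines cover $G$, it is minimal. The map $\pi$ sends natural vertices to natural vertices, so every natural edge of $G$ lies in the image of a natural edge of $S$.

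The segment $[f(s),q]$ has a legal lift to $G$. Indeed, let $z,z^+$ be consecutive vertices of this segment, and let $x$ be the vertex preceding $y_{z^+}$ on the first ray. Then $f(x)=z$, and $f([y_z,x])$ avoids $z^+$. Its points are therefore closer to $z$ than to $q$, so $D(y_z,x)\le\tau$. Thus $\pi(y_z)$ and $\pi(y_{z^+})$ are adjacent.

By lemma \ref{bbt}, the image in $X$ of the segment $[\pi(y_p),\pi(y'_p)]$ stays within $\vol(G)$ of $p$. Since $G$ is a tree, every vertex of $[y_p,y'_p]$ lies in a subsegment whose two endpoints are identified with a single point of that segment. Hence $D(y_p,y_p')\le \vol(G)+\tau$, and $\vol(G)\ge|v'|>|v''|$.

A legal path reading $v''$ is therefore too short to contain a translate of every natural edge of $G$. By lemma \ref{core}, the word $u$ is read inside a natural edge of $G$, hence inside one of $S$. \qed

\medskip
Together with lemmas \ref{lip} and \ref{rose}, this gives the following.

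\begin{cor}\label{prim}
If $u\prec_{a+2}v$ and $v\in L(S)$, then $u$ is an edge word of $R(S)$, and it is read on the axis of a primitive element. \qed
\end{cor}

\subsection{Growth of heights along fold paths}\label{sec2.3}

\begin{lemma}\label{colors}
Let $S_0\to\dots\to S_k$ be a fold path of free actions with $d(S_0,S_k)\ge 24n$, and let $E$ be a natural edge of $S_k$. Let $H$ be the subgroup generated by all $g$ such that $E$ and $gE$ lie in the image of a common natural edge of $S_0$. Then $H$ is not contained in a proper free factor.
\end{lemma}

\noindent\textit{Proof} : Otherwise $H$ fixes a vertex $t$ in a free splitting $T$. Give the edge $gE$ the \emph{color} $gt$, and give the same color to each segment of $S_i$ that maps homeomorphically onto $gE$. By definition of $H$, a natural edge of $S_0$ carries at most one color, and hence so does a natural edge of $S_i$.

Let $\hat S_i$ be obtained from $S_i$ by collapsing everything that is not colored. Its edges are the colored segments, and the maps $\hat S_i\to\hat S_{i+1}$ are simplicial, onto and color-preserving. Call a vertex of $\hat S_i$ \emph{mixed} if its edges carry at least two colors. A mixed vertex is the image of a natural vertex of $S_i$, so there are at most $2n-2$ orbits of them.

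Mixed vertices map to mixed vertices. Conversely, every color at a mixed vertex $x\in\hat S_{i+1}$ appears at a mixed preimage of $x$. To see this, lift an edge at $x$ of that color and an edge at $x$ of another color, and join the lifts by a path. The image of this path goes from one component of $\hat S_{i+1}-\{x\}$ to another. Consider the first time it enters a component whose edge at $x$ does not have the given color. At that time, the path is at a mixed preimage of $x$ which carries that color.

Let $\chi_i$ be the sum of $1-\rk\Stab(x)$ over the orbits of mixed vertices of $\hat S_i$, so that $-n\le\chi_i\le 2n-2$. Let $x\in\hat S_{i+1}$ be mixed, and let $x_1,\dots,x_m$ represent the $\Stab(x)$-orbits of its mixed preimages. Since $\Stab(x)$ acts on $\hat S_i$ with trivial edge stabilizers, a free product of conjugates of the groups $\Stab(x_j)$ is a free factor of $\Stab(x)$. It follows that $\chi_{i+1}\le\chi_i$. If equality holds, then each mixed vertex has exactly one mixed preimage, which has the same set of colors.

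Now blow up each vertex $x$ of $\hat S_i$ into a copy $T_x$ of the subtree of $T$ spanned by its colors, attaching each edge at its color. This gives a tree $B_i$ with trivial edge stabilizers. Collapsing the edges that come from $\hat S_i$ gives a tree $\Sigma_i$, whose edges are those of the trees $T_x$. It maps equivariantly to $T$, so it has no global fixed point. The minimal subtrees of $B_i$ and $\Sigma_i$ are thus free splittings, and the latter is at distance at most $3$ from $S_i$.

If $\chi_{i+1}=\chi_i$, then the induced map $\Sigma_i\to\Sigma_{i+1}$ is bijective on edges, so it is an isomorphism. The fold path therefore splits into at most $3n-1$ parts, each of diameter at most $6$. This gives $d(S_0,S_k)\le 6(3n-1)+2(3n-2)<24n$. \qed

\begin{prop}\label{growth}
There exists $b$ such that the following holds. If $S_i\to S_j$ is part of a fold path to $X$, and $d(S_i,S_j)\ge b$, then $S_i$ has an edge word $w$ such that $u\prec w$ for all edge words $u$ of $S_j$.
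\end{prop}

\noindent\textit{Proof} : In the situation of lemma \ref{colors}, any two orbits of natural edges $E,E'$ of $S_k$ are crossed by the image of a single natural edge of $S_0$. Otherwise $H$ would stabilize a component of the complement of the open translates of $E'$.

Consecutive trees of a fold path are at distance at most $2$. So a fold path whose endpoints are far enough apart can be divided into $3n$ parts, each of which satisfies the hypothesis of lemma \ref{colors}. Going backwards through these parts, and gaining one orbit each time, we find a natural edge in the first tree whose image crosses all the orbits of natural edges of the last tree.

Hence, if $d(S_i,S_j)$ is large, there are $i<l<j$ with $d(S_l,S_j)\ge24n$, and a natural edge $E^*$ of $S_i$ whose image crosses every orbit of natural edges of $S_l$. Let $P$ be the image of $E^*$ in $S_j$, and let $E\subset P$ be a natural edge. Every orbit contains such an edge.

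Suppose that $E$ and $gE$ lie in the image of a natural edge of $S_l$. Then $P$ contains $g_0E$ and $g_0gE$ for some $g_0\in F$. Both $g_0$ and $g_0g$ are returns of the image of $E$ in the image of $E^*$ in $X$. By lemma \ref{colors}, these returns are not contained in a proper free factor. In particular $P$ contains two translates of $E$, and their images in $X$ have disjoint interiors. Applying this twice gives four copies. \qed

\subsection{The nesting property and the distance formula}

From now on, we let $c=32n$.

\begin{prop}\label{nest}
Let $v,w\in L(S)$ with $h(w)\ge h(v)+c$. Then every word $u$ with $u\prec_c v$ is a subword of $w$.
\end{prop}

\noindent\textit{Proof} : By corollary \ref{prim}, there are subwords $v'$ of $v$ and $w'$ of $w$ which are edge words of $R(S)$, with $u\prec_{9n}v'$ and $h(w')\ge h(w)-a-2$. Let $G$ be the last tree on the fold path of $S$ with $\eta(G)>h(v)$. Comparing it with the next tree, by proposition \ref{edge} and lemma \ref{lip}, we get $\eta(G)\le h(v)+a+3$.

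Both $v'$ and $w'$ are read by legal paths in $G$. The first path contains no natural edge of height $\eta(G)$, so $u$ is an edge word of $G$ by lemma \ref{core}. As $h(w')-9n>\eta(G)$, the same lemma shows that the second path contains a translate of every natural edge. So $u$ is a subword of $w'$. \qed

\begin{cor}\label{ultra}
If $u\prec_c v$, $v\in L(S)$ and $h(S,S')\ge h(v)+c$, then $u\in L(S')$. Moreover, for all $S,S',S''$, we have
\[h(S,S'')\ge\min\{h(S,S'),h(S',S'')\}-2c.\]
\end{cor}

\noindent\textit{Proof} : The first assertion is immediate. For the second, let $m$ be the minimum, which we may assume to be at least $2c$. Apply the first assertion to $S'$ and $S''$, with a word $v\in L(S)\cap L(S')$ of height $m-c$. \qed

\begin{lemma}\label{convex}
There exists $c'$ such that $h(G)\ge h(S,S')-c'$ for every vertex $G$ on a geodesic from $S$ to $S'$.
\end{lemma}

\noindent\textit{Proof} : Let $R=R(S)$ and $R'=R(S')$, and consider a fold path from $R$ to $R'$. By theorem \ref{hm} and lemma \ref{lip}, it is enough to prove the following: if
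\[u_0\prec u_1\prec_n u_2\prec u_3\prec_a u_4\in L(R)\cap L(R'),\]
then $u_0\in L(G)$ for every $G$ on this fold path. Suppose that $u_0$ cuts $G$. In this proof, lengths and legality in $G$ refer to the map $\phi:G\to R'$.

Let $E$ be a longest natural edge of $G$, and let $\lambda$ be its length, so that $\vol(G)<3n\lambda$. By lemma \ref{lip}, the word $u_1$ cuts the collapse of $G$ that keeps only the orbit of $E$. Let $J$ be a copy of $u_2$. It contains $4^n\ge 8n$ copies of $u_1$, so at least $8n$ translates of $E$ separate $J^-$ from $J^+$. They span a segment $P\subset G$ of length at least $8n\lambda$, which lies on every line from $J^-$ to $J^+$.

We claim that $P$ is legal. By proposition \ref{edge} and lemma \ref{rose}, the word $u_3$ is read in a fundamental domain of the axis in $X$ of an element $\alpha$ whose length in $R$ is at most two natural edges. Natural edges of $R$ map to legal paths in $G$, so the axis of $\alpha$ in $G$ has at most two illegal turns per period. On the other hand, that fundamental domain contains three distinct translates $g_iJ$. So the axis in $G$ contains the segments $g_iP$, and the cosets $\langle\alpha\rangle g_i$ are distinct. An illegal turn in $P$ would give three illegal turns per period. This proves the claim.

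Thus $\phi(P)$ is a segment of length greater than $2\vol(G)+1$. By lemma \ref{bbt}, an edge in its middle separates $J^-$ from $J^+$. So $u_2$ cuts $R'$, a contradiction. \qed

\begin{theo}\label{formula}
There exists $K$ such that for all $S,S'$, the number $\Delta=h(S)+h(S')-2h(S,S')$ satisfies $\frac12\Delta\le d(S,S')\le K\Delta+K$, and
\[h(S,S')-K\le (S|S')\le Kh(S,S')+K.\]
\end{theo}

\noindent\textit{Proof} : The first inequality follows from lemma \ref{lip}. Let $G$ be a vertex on a geodesic from $S$ to $S'$ which is at bounded distance from geodesics $[X,S]$ and $[X,S']$. Then $d(X,G)=(S|S')+O(1)$.

The fold path of $S$ contains a tree $G_1$ at bounded distance from $G$, and $\eta(G_1)=h(G)+O(1)$. Apply proposition \ref{growth} repeatedly on either side of $G_1$. We get
\[h(G)\ge\frac{d(X,G)}{b+1}-O(1),\qquad h(S)-h(G)\ge\frac{d(G,S)}{b+1}-O(1).\]
The edge words of $G_1$ are edge words of $R(S)$, so proposition \ref{edge} and lemma \ref{lip} give $h(S,G)\ge h(G)-O(1)$. The same estimates hold for $S'$. By corollary \ref{ultra} and lemma \ref{convex}, we deduce that $h(S,S')=h(G)+O(1)$. The theorem follows, since $h(G)\le d(X,G)$ and $d(S,S')=d(S,G)+d(G,S')$. \qed

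\section{The boundary of the sphere complex}\label{sec3}

A sequence $(S_k)$ of free splittings is \emph{asymptotic} to $\Lambda\in\EL$ if every word of $L(\Lambda)$ belongs to $L(S_k)$ for all large $k$. We prove the first part of the main theorem in the following form.

\begin{theo}\label{boundary}
There is an $Out(F_n)$-equivariant homeomorphism $\xi:\EL\to\partial FS_n$ such that a sequence converges to $\xi(\Lambda)$ if and only if it is asymptotic to $\Lambda$.
\end{theo}

\subsection{A few facts about ending laminations}

A line $\ell$ is recurrent exactly when $g_k\ell\to\ell$ for some sequence of distinct elements $g_k\in F$. The topology of $\EL$ is generated by the sets of laminations that meet a given open set of lines. So neither $\EL$ nor its topology depends on the basis, and $Out(F_n)$ acts on it. A lamination $\Lambda$ is determined by $L(\Lambda)$.

\begin{lemma}\label{chain}
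A set of words is the set of subwords of a recurrent filling line if and only if it is the set of subwords of the terms of an infinite chain $u_0\prec u_1\prec\cdots$.
\end{lemma}

\noindent\textit{Proof} : Let $\ell$ be recurrent and filling, and let $I\subset\ell$ be a segment. Suppose that all $g$ with $gI\subset\ell$ lie in a proper free factor $A$. Let $J$ be a segment with $I\subset J\subset\ell$. Infinitely many translates $gJ$ lie in $\ell$, and all these $g$ are in $A$. They accumulate at an end of $\ell$, which is then in $\partial A$. So some $gJ$ lies in $X_A$, and hence so does $J$. Thus $\ell\subset X_A$, a contradiction.

Chains of free factors have bounded length, so finitely many of the returns of $I$ already fail to lie in a proper free factor. Hence every subword $u$ of $\ell$ satisfies $u\prec v$ for some subword $v$ of $\ell$. This gives a chain that exhausts $\ell$.

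Conversely, given a chain, choose copies $I_0\subset I_1\subset\cdots$, where $I_k$ is the second of four disjoint copies of $u_k$ in $I_{k+1}$. Their union is a recurrent line with the required subwords. If it were not filling, all the words $u_k$ would lie in a single set $L(S)$, contradicting lemma \ref{lip}. \qed

\medskip
Let $\Lambda\in\EL$, and let $\alpha_k$ be primitive elements whose axes converge to a line defining $\Lambda$. If $\alpha_k$ is elliptic in $S_k$, then $(S_k)$ is asymptotic to $\Lambda$. In particular, any finitely many words of $L(\Lambda)$ lie in a common set $L(S)$, so proposition \ref{nest} applies to the words of $L(\Lambda)$. Let $h(\Lambda,\Lambda')$ be the supremum of the heights of the words in $L(\Lambda)\cap L(\Lambda')$.

\begin{lemma}\label{top}
We have $h(\Lambda,\Lambda')=\infty$ if and only if $\Lambda=\Lambda'$, and $\Lambda_i\to\Lambda$ if and only if $h(\Lambda_i,\Lambda)\to\infty$. If $(S_k)$ and $(S'_k)$ are asymptotic to $\Lambda$ and $\Lambda'$, then
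\[h(\Lambda,\Lambda')\le\liminf h(S_k,S_k')\le\limsup h(S_k,S'_k)\le h(\Lambda,\Lambda')+c.\]
\end{lemma}

\noindent\textit{Proof} : By lemma \ref{chain}, the set $L(\Lambda)$ contains words of all heights, and every $u\in L(\Lambda)$ satisfies $u\prec_c v$ for some $v\in L(\Lambda)$. By proposition \ref{nest}, we then have $u\in L(\Lambda')$ whenever $h(\Lambda,\Lambda')\ge h(v)+c$. This proves the first sentence.

Only the last of the inequalities needs an argument. Fix $m\ge c$, and words $w\in L(\Lambda)$ and $w'\in L(\Lambda')$ of height $m+c$. For large $k$, they lie in $L(S_k)$ and $L(S'_k)$ respectively. If $h(S_k,S_k')\ge m$ for such a $k$, choose $u\prec_c v$ in $L(S_k)\cap L(S'_k)$, of heights $m-c$ and $m$. By proposition \ref{nest}, the word $u$ is a subword of both $w$ and $w'$, so $h(\Lambda,\Lambda')\ge m-c$. \qed

\subsection{Identification of the boundary}

\noindent\textit{Proof of theorem \ref{boundary}} : If $(S_k)$ and $(S_k')$ are asymptotic to $\Lambda$, then $h(S_k,S'_l)\to\infty$ as $k,l\to\infty$. By theorem \ref{formula}, all such sequences converge to a single boundary point, which we call $\xi(\Lambda)$. Using sequences built from primitive elements as above, we see that $\xi$ is equivariant.

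By lemma \ref{top} and theorem \ref{formula}, the product $(\xi(\Lambda)|\xi(\Lambda'))$ is comparable to $h(\Lambda,\Lambda')$, up to additive and multiplicative constants. So $\xi$ is a homeomorphism onto its image.

Let now $(S_k)$ be any sequence that converges to a boundary point. It remains to show that it is asymptotic to some $\Lambda$. This gives the surjectivity of $\xi$ and, since $\xi$ is injective, the convergence criterion.

Let $M$ be the set of words that belong to $L(S_k)$ for all large $k$. By theorem \ref{formula}, for every $m$ there is $k$ such that $h(S_k,S_l)\ge m+2c$ for all $l\ge k$. By corollary \ref{ultra}, applied to a word of height $m+c$ in $L(S_k)$, the set $M$ contains a word of height $m$. Let
\[L=\{u\mid u\prec_c v\text{ for some }v\in M\}\subset M.\]
This set is closed under taking subwords, and it contains pairs $w\prec w'$ with $h(w)$ arbitrarily large. By proposition \ref{nest}, each word of $L$ is a subword of all sufficiently high words of $M$. Hence any finitely many words of $L$ are subwords of some $w$ with $w\prec w'\in L$.

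Enumerating $L$, we obtain an infinite chain whose set of subwords is $L$. By lemma \ref{chain}, this is the set of subwords of a recurrent filling line, which is locally primitive by corollary \ref{prim}. So $L=L(\Lambda)$ for some $\Lambda\in\EL$, and $(S_k)$ is asymptotic to $\Lambda$. \qed

\begin{cor}
Let $\cdots\to S_2\to S_1\to S_0=X$ be an infinite sequence whose finite parts are fold paths. It is unbounded in $FS_n$ if and only if some recurrent filling line $\ell\subset X$ has a legal lift to every $S_k$. In this case $\ell$ defines an ending lamination $\Lambda$, and $S_k\to\xi(\Lambda)$.
\end{cor}

\noindent\textit{Proof} : If the sequence is unbounded, then it converges to some $\xi(\Lambda)$ by theorems \ref{hm} and \ref{boundary}. By lemma \ref{chain} and proposition \ref{edge}, each word of $L(\Lambda)$ is an edge word of $S_k$ for large $k$, so it is read by a legal path in every $S_k$. The maps $S_k\to X$ have finite fibers, so the leaves of $\Lambda$ have legal lifts.

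Conversely, let $u$ be a subword of $\ell$, and choose subwords $u\prec u'\prec_{9n}v$ of $\ell$. Each fold decreases the volume, so $\vol(S_k)>|v|$ for large $k$. Then $u\in L(S_k)$ by lemma \ref{core} and proposition \ref{edge}. We conclude by corollary \ref{prim} and theorem \ref{boundary}. \qed

\section{Finiteness of the dimensions}\label{sec4}

The aim of this section is to prove the following statement, and to deduce the second part of the main theorem.

\begin{prop}\label{select}
There exist $N,Q$ such that for every integer $t_0\ge1$, one can choose for each $S$ with $h(S)\ge t_0+Q$ a word $\Phi(S)\in L(S)$ of height at least $t_0$, in such a way that $\Phi$ takes at most $N$ values on each set $\{S\mid h(S,S_0)\ge t_0+Q\}$.
\end{prop}

We would like to select the first word of a given height, in a fixed enumeration, inside some higher word of $L(S)$. This choice may take many values, because a word can run through a fixed free factor along many different paths. We show that when this happens, there is a free factor shared by all nearby splittings, and we then select a word leaving its minimal subtree.

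\subsection{A few facts about low and high edges}

\begin{lemma}\label{periodic}
Let $g\ne1$, and assume that its axis in $X$ has a fundamental domain of height at most $s$. If an edge word $w$ of a foldable map $G\to X$ is read on this axis, then $h(w)\le s+10n+3$.
\end{lemma}

\noindent\textit{Proof} : Let $\lambda$ be the translation length of $g$, and let $V=n+\lambda$. A segment of the axis of length at most $V+\lambda$ is covered by $n+3$ consecutive translates of the fundamental domain. By (\ref{concat}), its height is at most $s+n+2$. If the lemma fails, we can therefore find $u\prec_{9n}v\prec w$ with $|u|>V+\lambda$.

Fold $G\to X$ one unit edge at a time, until reaching a tree $G'$ of volume $V$. This is possible since $\vol(G)\ge|w|>V>n$, and $G'$ is minimal since it is covered by legal lines. Let $P\subset G'$ be a legal lift of a copy of $w$ on the axis of $g$.

Two legal paths with the same image coincide outside the $V$-neighborhoods of their endpoints. This follows from lemma \ref{bbt}, applied to the segment joining their initial points and to the segment joining their terminal points. Comparing $P$ with $gP$, we see that the part of $P$ at distance more than $V+\lambda$ from its endpoints lies on the axis of $g$ in $G'$, which has period $\lambda<V$. This part misses an orbit of unit edges, and it reads a word containing $v$. By lemma \ref{core}, the word $u$ is read inside a natural edge, so $|u|\le V$, a contradiction. \qed

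\medskip
Let $p=20n$, and fix an integer $t\ge1$. For a foldable map to $X$, call a natural edge \emph{low} if its image has height at most $t$, and \emph{high} if its image has height at least $t+3p$. A \emph{low component} is a component of the union of the low edges and the natural vertices.

We say that the map, or its domain $G$, is \emph{$t$-adapted} if every natural edge is low or high, some edge is high, and the map is injective on each low component. We denote all such maps by $f$. By lemma \ref{core},
\begin{equation}\label{low}
\text{every segment in the image of a low component has height at most } t+9n.
\end{equation}

For an oriented high edge $E$, let $o(E)\in X$ be the image of its origin. Two oriented high edges $E,E'$ of $t$-adapted trees are \emph{parallel} if $[o(E),o(E')]$ has height at most $t+p$, and $f(E)\cap f(E')$ has height at least $t+2p-1$.

\begin{lemma}\label{parallel}
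If $E'$ and $gE'$ are both parallel to $E$, then $g=1$.
\end{lemma}

\noindent\textit{Proof} : The segment $f(E')$ enters $f(E)$ at a point of $[o(E),o(E')]$. Comparing heights, we see that it then follows $f(E)$ in the positive direction. The same holds for $f(gE')$. By (\ref{concat}), the segments $f(E')$ and $gf(E')$ thus share a segment of height at least $t+2p-2$, on which their orientations agree.

If $g\neq 1$, this common segment lies on the axis of $g$. The segment $[o(E'),go(E')]$ contains a fundamental domain of this axis, and has height at most $t+p+1$. This contradicts lemma \ref{periodic}. \qed

\medskip
Let $\T$ be a nonempty family of $t$-adapted trees. Let $\A(\T)$ be the set of nontrivial groups of the form $\bigcap_{G\in\T}\Stab(C_G)$, where $C_G$ is a low component of $G$. Such a group determines the components $C_G$.

For finite $\T$, this is a meet of free factor systems, hence a free factor system (\cite[section 2.6]{BFH2}). The sum of $2\rk A-1$ over its conjugacy classes lies between $0$ and $2n-2$, and it decreases whenever enlarging $\T$ changes $\A(\T)$. So for every $\T$, there is a subfamily $\T_0$ with at most $2n$ elements such that $\A(\T_0)=\A(\T)$. For the same reason, $\A$ takes fewer than $2n$ values on any chain of families.

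\begin{de}
A \emph{flag} for $\T$ is a pair $(A,J)$, where $A\in\A(\T)$ and $J=[x,y]\subset X$, such that
\begin{enumerate}
\item $J\cap X_A=\{x\}$,
\item $J$ has height $t+2p$, and its proper initial segments have smaller height, and
\item for every $G\in\T$, there is a high edge $E_G$, issuing from the low component stabilized by $A$, with $y\in f(E_G)$.
\end{enumerate}
\end{de}

The image of that low component contains $X_A$. So $[x,o(E_G)]$ has height at most $t+9n$ by (\ref{low}). Hence $J$ ends with a positively oriented subsegment of $f(E_G)$, of height at least $t+2p-1$. In particular, the edges $E_G$ are pairwise parallel.

\begin{lemma}\label{fewflags}
There are at most $N_1=(6n)^{2n}$ orbits of flags for $\T$.
\end{lemma}

\noindent\textit{Proof} : Let $\T_0$ be as above, and let $G_0\in\T_0$. It is enough to show that the orbits of the oriented edges $E_G$, for $G\in\T_0$, determine the orbit of the flag.

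Given two flags with the same such orbits, translate one of them so that they have the same edge $E_{G_0}$. By lemma \ref{parallel}, they then have the same edge $E_G$ for all $G\in\T_0$, hence the same group $A$. Both segments $J$ are initial segments of the geodesic from $X_A$ to the terminal point of $f(E_{G_0})$. By the second condition, they are equal. \qed

\medskip
Fix an enumeration of all words. For a word $w$ of height at least $t$, let $\mu_t(w)$ be the first of its subwords of height $t$ in this enumeration.

\begin{lemma}\label{flags}
There exists $N_2$ such that the following holds. Let $\T$ be a nonempty family of $t$-adapted trees, and let $\mathcal W$ be a set of words. Assume that each $w\in\mathcal W$ is a reduced concatenation $zmz$, where $m$ may be empty, and that for all $G\in\T$:
\begin{enumerate}
\item $h(z)\ge\eta(G)+4$,
\item every edge word of $G$ is a subword of $w$, and
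\item $w$ is read by a legal path in $G$.
\end{enumerate}
If $\mu_t$ takes more than $N_2$ values on $\mathcal W$, then $\T$ has a flag.
\end{lemma}

\noindent\textit{Proof} : For each orbit of flags for $\T_0$ that are not flags for $\T$, add to $\T_0$ a tree of $\T$ for which the third condition on flags fails. We get a family $\T_1$ of at most $2n+N_1$ trees, with $\A(\T_1)=\A(\T)$ and with the same flags as $\T$. Let $N_2=(6n)^{2(2n+N_1)}+1$, and fix $G_0\in\T_1$.

By the second assumption, at most one value of $\mu_t$ on $\mathcal W$ is an edge word of a tree of $\T$. Let $u=\mu_t(w)$ be another value.

We can write $w=w^-uw^+$, where both $w^-$ and $w^+$ have height at least $h(z)-2$. Indeed, if the left part of some occurrence of $u$ has smaller height, then by (\ref{concat}) this occurrence lies in the first $z$, and the rest of $z$ has height at least $h(z)-1$. We then use the corresponding occurrence in the second $z$. The case of the right part is symmetric.

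Fix a copy $W\subset X$ of $w$, and a legal lift of $W$ to each $G\in\T_1$. As $u$ is not an edge word, its lift meets a low component $C_G$. By (\ref{concat}), (\ref{low}) and the first assumption, the lift of $W$ leaves $C_G$ on both sides through entire high edges $E_G^-$ and $E_G^+$. We orient them away from $C_G$. As $h(u)=t$, the lift of $u$ lies in the segment spanned by $E_G^-$ and $E_G^+$.

Each point $o(E_G^+)$ is joined to a point of the copy of $u$ by a segment of height at most $t+9n$, and all the segments $f(E_G^+)$ run along $W$ in the same direction. So by (\ref{concat}), the edges $E^+_G$ are pairwise parallel. The same holds for the edges $E_G^-$.

By the choice of $N_2$, there are two such words $w,\bar w$ with $\mu_t(w)\ne\mu_t(\bar w)$, for which $E^\pm_G$ and $\bar E_G^\pm$ lie in the same orbits for all $G\in\T_1$. Translate so that $\bar E^+_{G_0}=E^+_{G_0}$, and write $\bar E^-_{G_0}=gE^-_{G_0}$. By lemma \ref{parallel}, we have $\bar E_G^+=E_G^+$ and $\bar E_G^-=gE_G^-$ for all $G\in\T_1$. So $g$ stabilizes every $C_G$.

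If $g=1$, then the segment spanned by $E_{G_0}^-$ and $E_{G_0}^+$ reads a common subword of $w$ and $\bar w$, which contains both $\mu_t(w)$ and $\mu_t(\bar w)$. This forces $\mu_t(w)=\mu_t(\bar w)$. Hence $g\ne1$, and $A=\bigcap_{G\in\T_1}\Stab(C_G)$ belongs to $\A(\T_1)$.

Let $y'$ be the first of the terminal points of the segments $f(E_G^+)$ along $W$. It lies in all of them. Let $x$ be its projection to $X_A$. By (\ref{low}), each segment $[x,o(E_G^+)]$ has height at most $t+9n$, so $[x,y']$ has height at least $t+3p-1$. Let $J=[x,y]$ be its shortest initial segment of height $t+2p$. Then $y\notin[x,o(E^+_G)]$, so $y\in[o(E_G^+),y']\subset f(E_G^+)$. Thus $(A,J)$ is a flag for $\T_1$, hence for $\T$. \qed

\subsection{Selection of words and end of the proof}

\noindent\textit{Proof of proposition \ref{select}} : We will choose constants $q_1<q<Q$, in this order, independently of $t_0$. To each $S$ with $h(S)\ge t_0+q$, we first attach an adapted tree and a word.

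Let $G^\circ$ be the last tree on the fold path of $S$ with $\eta(G^\circ)\ge t_0+9np$. As in the proof of proposition \ref{nest}, we have $\eta(G^\circ)\le t_0+O(1)$. There are at most $3n-3$ orbits of natural edges. So for some $t(S)=t_0+3pj$ with $0\le j<3n$, no natural edge has height strictly between $t(S)$ and $t(S)+3p$.

Replace each low component of $G^\circ$ by a copy of its image in $X$. This gives a factorization $G^\circ\to G(S)\to X$. The high edges are unchanged, every other natural edge of $G(S)$ lies in the image of a low edge, and every natural vertex has at least three gates. Hence $G(S)$ is $t(S)$-adapted, and its edge words are edge words of $G^\circ$.

In a chain of maximal length in $L(S)$, take the terms $z\prec v$ of heights $t_0+q_1$ and $t_0+q_1+1$. Two of four disjoint copies of $z$ in $v$ have the same orientation, so $v$ has a subword $w(S)=zmz$.

\medskip
\noindent\textit{Claim} : If $q_1$ and then $q$ are large enough, and $h(S,S')\ge t_0+q$, then $w(S)$ and $G(S')$ satisfy the three assumptions of lemma \ref{flags}.

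\medskip
The first assumption holds for large $q_1$. For the second, let $u$ be an edge word of $G(S')$. Go back along the fold path of $S'$, applying proposition \ref{growth} $2c+3$ times. For large $q$ there is room to do so, since $h$ is Lipschitz. With proposition \ref{edge} and lemma \ref{lip}, this gives $u\prec_c v_1\prec_c v_2$, where $v_2\in L(S')$ has height at most $t_0+O(1)$. Then $v_1\in L(S)$ by corollary \ref{ultra}, and $u$ is a subword of $z$ by proposition \ref{nest}.

For the third assumption, the chain defining $w(S)$ continues as $v\prec_{a+2}v'\prec_c v''$, with $h(v'')=t_0+q_1+a+c+3$. By corollary \ref{ultra}, we have $v'\in L(S')$. By corollary \ref{prim}, the word $v$ is an edge word of $R(S')$, so it is read by a legal path in $G(S')$. This proves the claim.

\medskip
Let $Q=q+2c(4n+2)$, and define
\[\T^t_k(S)=\{G(S')\mid t(S')=t,\ h(S,S')\ge t_0+q+2ck\}.\]
Let $h(S)\ge t_0+Q$, and let $t=t(S)$. The families $\T_k^t(S)$, for $1\le k\le 4n+1$, are nested and contain $G(S)$. So we can choose $k=k(S)\le 4n-1$ with $\A(\T^t_k(S))=\A(\T^t_{k+2}(S))$.

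\medskip
\noindent\textit{Case 1} : The family $\T_k^t(S)$ has a flag. Choose one, say $(A,J)$, and let $\Phi(S)$ be the word given by the shortest terminal segment of $J$ of height $t$. This is an edge word of $G(S)$, hence a subword of $w(S)$ by the claim.

\medskip
\noindent\textit{Case 2} : It has no flag. Let $\Phi(S)=\mu_t(w(S))$.

\medskip
In both cases, the word $\Phi(S)$ lies in $L(S)$ and has height at least $t_0$. Now fix $S_0$, and consider the splittings $S$ with $h(S,S_0)\ge t_0+Q$ and with given values of $t$ and $k$. By corollary \ref{ultra}, we have
\[\T^t_{k+2}(S)\subset\T^t_{k+1}(S_0)\subset\T^t_k(S).\]
So $\A$ takes the same value on these three families, and every flag for $\T_k^t(S)$ is a flag for $\T^t_{k+1}(S_0)$. By lemma \ref{fewflags}, case 1 contributes at most $N_1$ values.

Suppose that one of these splittings, say $S_1$, falls in case 2. By corollary \ref{ultra}, each of our splittings $S$ satisfies $h(S,S')\ge t_0+q$ for all the splittings $S'$ in the definition of $\T_k^t(S_1)$. By the claim, lemma \ref{flags} applies to this family and to the words $w(S)$. As the family has no flag, case 2 contributes at most $N_2$ values. We can therefore take $N=12n^2(N_1+N_2)$. \qed

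\medskip
\noindent\textit{Proof of the second part of the main theorem} : Let $r\ge1$ be an integer. Divide the vertices of $FS_n$ into the annuli
\[Y_j=\{S\mid 3rj\le h(S)<3r(j+1)\}.\]
If $t_0=3rj-2r-Q$ is positive, divide $Y_j$ further into the fibers of the corresponding map $\Phi$. By theorem \ref{formula}, all the resulting pieces, including the undivided annuli, have diameter at most $2K(5r+Q)+K$.

By lemma \ref{lip}, a ball of radius $r$ meets at most two annuli, and any two of its points $S,S_0$ in $Y_j$ satisfy $h(S,S_0)\ge t_0+Q$. So this ball meets at most $2N$ pieces. Hence $FS_n$ has asymptotic dimension at most $2N-1$.

We turn to the boundary, which we identify with $\EL$. Fix $t_0\ge c$. For a word $v$, let $U_v$ be the set of all $\Lambda$ such that $L(\Lambda)\cap L(S)$ contains a word of height at least $t_0+Q$, for some $S$ with $\Phi(S)=v$. These sets are open. They cover $\EL$, because every word of $L(\Lambda)$ lies in some $L(S)$. Since any finitely many words of $L(\Lambda)$ lie in a single set $L(S_0)$, proposition \ref{select} shows that $\Lambda$ belongs to at most $N$ of them.

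Given a value $v$ of $\Phi$, choose subwords $u\prec_c v'$ of $v$, of heights $t_0-c$ and $t_0$. By proposition \ref{nest}, we have $u\in L(\Lambda)$ for all $\Lambda\in U_v$. By lemma \ref{top} and theorem \ref{formula}, the diameters of the sets $U_v$ in a visual metric thus tend uniformly to $0$ as $t_0\to\infty$.

So $\partial FS_n$ has open covers of arbitrarily small mesh and of multiplicity at most $N$. By a theorem of Kat\v{e}tov (\cite{Kat}), a metric space with this property has covering dimension at most $2(N-1)$. \qed

\end{document}
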